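\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{problem}[conjecture]{Problem}
\newcommand\mad{\mathrm{mad}}
\newcommand\ch{\mathrm{ch}}
\newcommand\cost{\mathrm{cost}}
\newcommand\eps{\varepsilon}
\newcommand\E{\mathbb E}
\newcommand\Prob{\mathbb P}
\newcommand\one{\mathbf 1}
\newcommand\LL{\mathcal L}

\begin{document}
\title{Acyclic list edge coloring of graphs\\ with no almost $\Delta$-regular subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An acyclic edge coloring is a proper edge coloring in which every cycle receives at least three colors. Hou proved that $\Delta(G)+2$ colors suffice when the maximum average degree $\mad(G)$ is less than $4$. We prove that, for every $\eps>0$ and all sufficiently large $\Delta$, a graph with maximum degree $\Delta$ and $\mad(G)\le(1-\eps)\Delta$ has an acyclic edge coloring from arbitrary lists of size $\Delta$. The list size is optimal, and the bound on $\mad(G)$ is asymptotically optimal. In particular, these graphs satisfy both the Acyclic Edge Coloring Conjecture and the List Edge Coloring Conjecture.
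\end{abstract}

\section{Introduction}

Graphs are simple and, apart from one auxiliary graph in Section 3, finite. We write $\Delta(G)$ for the maximum degree of $G$, and $\mad(G)$ for the largest average degree of a subgraph of $G$. Logarithms are natural.

A proper edge coloring is {\em acyclic} if no cycle uses only two colors. The least number of colors in such a coloring is the {\em acyclic chromatic index} $\chi'_a(G)$. We call $G$ {\em acyclically edge $k$-choosable} if, whenever each edge $e$ is given a list $\LL(e)$ of $k$ colors, there is an acyclic edge coloring that colors each edge from its list. The least such $k$ is denoted by $\ch'_a(G)$. The corresponding parameters for proper edge colorings are $\chi'(G)$ and $\ch'(G)$. All four parameters lie between $\Delta(G)$ and $\ch'_a(G)$.

The main open question on acyclic edge coloring is due to Fiam\v{c}\'{\i}k \cite{F} and to Alon, Sudakov and Zaks \cite{ASZ}.

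\begin{conjecture}\label{conj}
Every graph $G$ satisfies $\chi'_a(G)\le\Delta(G)+2$.
\end{conjecture}

For general graphs, Kirousis, Livieratos and Singh \cite{KLS} obtained a bound of about $3.142\Delta(G)$. Cai, Perarnau, Reed and Watts \cite{CPRW} obtained $(1+\eps)\Delta(G)+O(1)$ when the girth is large in terms of $\eps$. Among sparse graphs, Hou \cite{Hou} proved the conjecture for $\mad(G)<4$; see also Wang and Zhang \cite{WZ}. Anto, Basavaraju, Hegde and Kulamarva \cite{ABHK} showed that $\Delta(G)+5$ colors suffice for $3$-degenerate graphs, and that $\lceil(k+1)\Delta(G)/2\rceil+1$ colors suffice for $k$-degenerate graphs with $k\ge4$. Cranston \cite{C} proved that planar graphs of large maximum degree satisfy $\chi'_a(G)=\Delta(G)$.

The list version was studied by Lai and Lih \cite{LL} for several special classes. Exact results for lists are hard to obtain even without the condition on cycles. The List Edge Coloring Conjecture asserts that $\ch'(G)=\chi'(G)$, and Borodin, Kostochka and Woodall \cite{BKW} proved it when $\Delta(G)$ is at least about $\mad(G)^2/2$.

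For large maximum degree, we replace the constant $4$ in Hou's theorem by $(1-\eps)\Delta$, remove the two extra colors, and allow arbitrary lists.

\begin{theorem}\label{main}
For every $\eps>0$ there is $\Delta_0$ such that the following holds for every integer $\Delta\ge\Delta_0$. If $\Delta(G)\le\Delta$ and $\mad(G)\le(1-\eps)\Delta$, then $\ch'_a(G)\le\Delta$.
\end{theorem}

Since $\mad(G)\le\Delta(G)$, and $\mad(G)\le 2k$ for $k$-degenerate graphs, the next three statements follow at once.

\begin{corollary}
If $\Delta(G)\ge\Delta_0(\eps)$ and $\mad(G)\le(1-\eps)\Delta(G)$, then
$$\chi'(G)=\ch'(G)=\chi'_a(G)=\ch'_a(G)=\Delta(G).$$
\end{corollary}

\begin{corollary}
Every graph $G$ satisfies $\ch'_a(G)\le(1+o(1))\Delta(G)$ as $\Delta(G)\to\infty$.
\end{corollary}

\begin{corollary}
If $G$ is $k$-degenerate, $\Delta(G)\ge(2+\eps)k$, and $\Delta(G)$ is large in terms of $\eps$, then $\ch'_a(G)=\Delta(G)$. In particular, this equality holds for planar graphs of large maximum degree.
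\end{corollary}

Theorem \ref{main} says nothing about small $\Delta$, where Hou's theorem is not superseded.

The proof encodes a coloring as a matching in a hypergraph that avoids certain conflicts. Section 2 gives a matching theorem in the style of Delcourt and Postle \cite{DP}, Glock, Joos, Kim, K\"uhn and Lichev \cite{GJKKL}, and Joos, Mubayi and Smith \cite{JMS}. Those theorems concern conflicts of bounded size, whereas we need conflicts of growing size. The plan of that proof (sampling to girth five, a nibble, and completion from reserves) comes from \cite{DP}. In Section 3, the colors left over at a vertex are absorbed by means of Montgomery's robustly matchable graphs \cite{M}. The resulting changes are carried away along two-colored paths, and the bound on $\mad(G)$ makes these paths disperse.

\section{Properties of tile systems}

We begin with three known results.

\begin{fact}[see \cite{McD}]\label{azuma}
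Let $f$ be a function of independent variables, the $i$-th of which affects $f$ by at most $c_i$. Then $\Prob(|f-\E f|\ge t)\le2\exp(-2t^2/\sum c_i^2)$. If $f$ is a function of a uniformly random permutation of $N$ objects, and a transposition affects $f$ by at most $c$, then this probability is at most $2\exp(-t^2/(2Nc^2))$.
\end{fact}

\begin{fact}[\cite{BJ,BBL,PP}]\label{pivotal}
Let $q_1,\dots,q_N\in[0,1]$ have integer sum $k$. There is a random $k$-subset of $\{1,\dots,N\}$ that contains $i$ with probability $q_i$ and has the following properties. The memberships of any two elements are nonpositively correlated. If adding or removing one element affects $f$ by at most $c$, then $\Prob(|f-\E f|\ge t)\le2\exp(-t^2/(8kc^2))$, and this remains true after conditioning on whether a given element is present.
\end{fact}

Indeed, pivotal sampling is strongly Rayleigh \cite{BJ}. This property implies negative correlation and is preserved by conditioning \cite{BBL}, and it implies the stated concentration \cite{PP}.

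\begin{fact}[{\cite[Lemma 10.7]{M}}]\label{template}
For all large $M$ there is a bipartite graph of maximum degree at most $100$ with classes $X$ and $Y\cup Z$, where $|X|=3M$ and $|Y|=|Z|=2M$, such that $X$ can be perfectly matched to $Y\cup Z'$ for every $M$-subset $Z'$ of $Z$.
\end{fact}

Next we need a weighted form of the Lov\'asz Local Lemma. Consider countably many independent variables $v$, each taking finitely many values, and numbers $\eta_v\in(0,\frac12]$. A {\em term} is a nonnegative function $Y$ of a finite set of variables, called its {\em support}. Its {\em cost} is
$$\cost(Y)=\E Y\cdot\prod_{v\in{\rm supp}\,Y}(1-\eta_v)^{-1}.$$
A {\em test} is a finite sum of terms, and its cost is the sum of their costs. Given a family of tests, the {\em load} of $v$ is the total cost of all terms whose support contains $v$.

\begin{lemma}\label{LLL}
If every test has cost at most $1/4$ and every variable $v$ has load at most $\eta_v/2$, then in some outcome all tests are less than $1$.
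\end{lemma}

\begin{proof}
By compactness we may assume that there are finitely many tests. For each test, add a dummy variable with $\eta=1/2$ to the supports of its terms. All costs double, so now every variable $v$, dummy or not, has load at most $\eta_v$.

For a set $U$ of variables, let $f_i^U$ be the sum of the terms of test $i$ that are supported in $U$, and put $Z(U)=\E\prod_i\max(0,1-f_i^U)$. Then $Z(\emptyset)=1$, and it suffices to show that $Z(U)\ge(1-\eta_v)Z(U-v)$ for $v\in U$. We use induction on $|U|$. In the sums below, $Y$ runs over the terms with $v\in{\rm supp}\,Y\subseteq U$, and $i(Y)$ is the test containing $Y$. We have
\begin{align*}
Z(U-v)-Z(U)&\le\sum_Y\E\Big[Y\prod_{i\ne i(Y)}\max(0,1-f_i^{U-v})\Big]\\
&\le\sum_Y\E Y\cdot Z(U\setminus{\rm supp}\,Y)\le\sum_Y\cost(Y)\,Z(U-v).
\end{align*}
The second inequality uses independence and the fact that removing the dummy variable of $i(Y)$ removes that test. The third uses the induction hypothesis. The last sum is at most $\eta_vZ(U-v)$.
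\end{proof}

Given terms $Y_j$, an integer $s$ and a {\em threshold} $h>0$, the {\em power test} has the terms $s!\,h^{-s}\prod_{j\in J}Y_j$, where $|J|=s$. The following is immediate.

\begin{fact}\label{power}
Suppose that $\cost(\prod_{j\in J}Y_j)\le2\prod_{j\in J}a_j$ for all $s$-sets $J$, and that $\sum a_j\le\beta h$. Then the power test has cost at most $2\beta^s$. If the test is less than $1$ and every $Y_j$ is at most $b$, then $\sum Y_j<h+sb$.
\end{fact}

A {\em tile system} has a countable set of {\em points}, each of which is {\em required} or {\em spare}, and a family of {\em tiles}. Each tile $c$ has a nonempty set of points and a positive weight $w(c)$; different tiles may have the same points. A tile is either a {\em main} tile, all of whose points are required, or a {\em reserve} tile, exactly one of whose points is required.

The {\em degree} of a point is the total weight of the tiles containing it, and it splits into a main degree and a reserve degree. The {\em codegree} of two points is the total weight of the tiles containing both. Certain sets of pairwise disjoint tiles are declared to be {\em conflicts}. For a set $S$ of tiles we put $w(S)=\prod_{c\in S}w(c)$.

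\begin{lemma}\label{match}
Fix $k,\Gamma\ge1$, $z>1$ and $\alpha,\zeta\in(0,1)$, and let $n$ be sufficiently large. Suppose that a tile system has the following properties.
\begin{enumerate}
\item[(A1)] Tiles have at most $k$ points and weights in $[n^{-\Gamma},n^{-\alpha}]$. All codegrees are at most $n^{-\alpha}$.
\item[(A2)] All degrees are at most $\Gamma$. Every required point has main degree $1\pm n^{-\alpha}$ and reserve degree at least $\zeta$.
\item[(A3)] Conflicts have between $3$ and $\log^6n$ tiles, and $\sum_{C\ni c}z^{|C|}w(C-c)\le\Gamma$ for every tile $c$, where the sum is over conflicts.
\item[(A4)] For every set $S$ of at least two tiles, $\sum w(C\setminus S)\le n^{-\alpha}$, where the sum is over the conflicts $C\supsetneq S$ with $|C|\le\sqrt{\log n}$.
\end{enumerate}
Then some set of pairwise disjoint tiles covers all required points and contains no conflict.
\end{lemma}

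\begin{proof}
We may assume that no conflict contains another. Put $g=\sqrt{\log n}$ and $D=\log^{20}n$. All power tests will have $s=\lceil\log^2n\rceil$. Choose $T$ large in terms of $k,\Gamma,\zeta$, and then a small constant $\theta>0$. Implicit constants may depend on $T$ but not on $\theta$. Put
$$R=\lceil T/\theta\rceil,\qquad z_r=\sqrt z\,(1-\theta^{3/2})^r,\qquad\psi_r=D^{3r+2}z^{-g/2},\qquad\Gamma_1=2k+3\Gamma.$$
For $r\le R$ we have $z_r\ge1$ and $\psi_r<1$.

A conflict is {\em short} if it has at most $g$ tiles, and {\em long} otherwise. It keeps this name when it later shrinks. The {\em star} of a point is the set of tiles containing it. Let $H$ be the hypergraph on the tiles whose edges are the stars and the short conflicts. Cycles in $H$ are Berge cycles.

We construct a set of {\em accepted} tiles in $R$ rounds. Throughout, we keep a set of {\em live} tiles with weights $x(c)$, disjoint from the accepted tiles. A conflict is discarded once one of its tiles is neither live nor accepted; otherwise it is replaced by its live part. After round $r$, let $\Phi(c)$ and $\Psi(c)$ be the sums of $\prod_{d\in C-c}z_rx(d)$ over the short and the long conflicts $C\ni c$, respectively. We maintain the following, where degrees refer to the weights $x$.
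\begin{enumerate}
\item[(I1)] Each $x(c)$ is within a factor $\exp(2\Gamma_1\theta r)$ of $1/D$. Thus $x(c)=\Theta(1/D)$.
\item[(I2)] Every conflict has at least two tiles, and $H$ has no cycle of length at most $4$.
\item[(I3)] $\Phi(c)\le2\Gamma+(r+1)D^{-1/2}$ and $\Psi(c)\le\psi_r$ for all live tiles $c$.
\item[(I4)] Uncovered required points have main degree $1\pm O(\theta^{1/4})$ and reserve degree at least $\frac\zeta2(1+\theta/3)^r$. Spare points have degree at most $2\Gamma$.
\end{enumerate}

\medskip\noindent{\bf Step 1: sampling.} Keep each tile $c$ independently with probability $Dw(c)$. The kept tiles become live, with $x(c)=1/D$. We apply Lemma \ref{LLL} with $\eta_c=w(c)$ and four kinds of tests.

(i) For each point and each of the two kinds of tiles, take the indicator that the number of kept tiles of this kind at the point differs from its mean by more than $D^{2/3}$. By Chernoff's bound the cost is $\exp(-\Omega(D^{1/3}))$.

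(ii) The tiles of a cycle of $H$ are its linking tiles together with all tiles of its conflicts. For each cycle of length at most $4$ whose tiles do not include all tiles of a shorter cycle, take the indicator that all its tiles are kept. We claim that the weights of these tile sets through a given tile $c$ sum to at most $w(c)n^{-\alpha+o(1)}$. As $D^{4g}=n^{o(1)}$, the load on $c$ is then $o(w(c))$.

For a cycle formed by two stars, the claim is the codegree bound. A star and a conflict share at most one tile. For two conflicts $C\ni c$ and $C'$, we sum over $C$ by (A3), over the at most $2^g$ choices of $C\cap C'$, and over $C'$ by (A4). For a longer cycle, start at an edge containing $c$ and follow the cycle; each edge contributes a factor $O(g^2)$. If one of the other edges is a conflict, we sum over it last and use (A4). Otherwise two consecutive edges among the others are stars, and we sum over their linking tile last and use the codegree bound.

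(iii) For each $c$, take the power test with threshold $2\Gamma$ for the terms $(z_0/D)^{|C|-1}\one[C-c\text{ is kept}]$, where $C\ni c$ is short. We retain only those products whose conflicts are disjoint apart from $c$. The other products vanish if $c$ is kept and the tests (ii) are passed. The cost is at most $2^{1-s}$, and each variable occurs in at most $g\Gamma n^{\Gamma g}$ of these tests.

(iv) For each $c$, take $\psi_0^{-1}\sum(z_0/D)^{|C|-1}\one[C\text{ is kept}]$, summed over the long conflicts $C\ni c$. By (A3) its cost is $O(w(c)/D)$. The load of these tests on a tile $d$ is $O(w(d)D^{-1}\log^6n)$.

Since $w(c)\ge n^{-\Gamma}$, every load is $o(w(c))$. Lemma \ref{LLL} and Fact \ref{power} give (I1)--(I4) for $r=0$, with main degrees $1\pm2D^{-1/3}$.

\medskip\noindent{\bf Step 2: one round.} Activate each live main tile $d$ independently with probability $\theta x(d)$, and put $\eta_d=\theta^{7/4}x(d)$. For a live tile $c$, let $N(c)$ be the set of live main tiles that meet $c$ or form a short conflict of size two with $c$. Its total weight is at most $\Gamma_1$. We say that $c$ {\em survives} if no tile of $N(c)$ is activated, which has probability $p_c\ge1-\theta\Gamma_1$.

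The new weight of $c$ is $x'(c)=(1-\theta)x(c)/p_c$ for a main tile, and $x'(c)=x(c)/p_c$ for a reserve tile. This preserves (I1). Let $W(c)$ be $1$ if $c$ is activated, $z_{r+1}x'(c)$ if $c$ survives, and $0$ otherwise. Then $\E W(c)\le z_{r+1}x(c)$.

By (I2), disjoint tiles $c,c'$ satisfy $|N(c)\cap N(c')|\le3$. So if $S$ consists of at most $\log^6n$ pairwise disjoint tiles, the probability that given members of $S$ all survive is at most $\exp(O(|S|^2/D))\le2$ times the product of their $p_c$. Expand $\prod_{c\in S}W(c)$ according to which tiles are activated. Each set $N(c)$ contributes a factor $\exp(O(\theta^{7/4}))$ to the cost, so
\begin{equation}\label{prod}
\cost\Big(\prod_{c\in S}W(c)\Big)\le2\prod_{c\in S}(1-\theta^2)z_rx(c).
\end{equation}
We use five kinds of tests.

(a) For two intersecting tiles, and for each short conflict, take the indicator that all these tiles are activated. The load on $d$ is $O(\theta^2x(d))$.

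(b) For each point $q$ and each kind of tile, consider the sum of $x'(c)$ over those tiles $c\ni q$ of this kind for which some member of $N(c)$ not containing $q$ is activated. By (I2) its summands are independent. They are $O(1/D)$, and the mean of the sum is $O(\theta)$. Take the indicator that the sum differs from its mean by more than $\theta^{5/4}$. By Bernstein's inequality the cost is $\exp(-\Omega(\theta^{3/2}D)+O(\theta^{7/4}D))$.

(c) For each point $q$, take the power test with threshold $\theta^{5/4}$ for the terms $x'(c)\one[C-c\text{ is activated}]$, where $q\in c\in C$ and $C$ is short with at least three tiles. By (I2) these terms have disjoint supports, and by (I3) their costs sum to $O(\theta^2)$. So the test has cost at most $2^{1-s}$.

(d) For each $c$, take the power test with threshold $2\Gamma+(r+1)D^{-1/2}$ for the terms
$$\one[\text{not all of }C-c\text{ is activated}]\prod_{d\in C-c}W(d),$$
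where $C\ni c$ is short. These terms are $O(1/D)$. By (I2) the tiles occurring in them are distinct and pairwise disjoint. Hence by (\ref{prod}) the cost is at most $2(1-\theta^2)^s$.

(e) For each $c$, take $\psi_{r+1}^{-1}\sum\prod_{d\in C-c}W(d)$, summed over the long conflicts $C\ni c$. By (\ref{prod}) the cost is at most $2D^{-3}$. A tile lies in $O(D)$ of the sets $N(\cdot)$, and all live weights are comparable, so the load of these tests on a variable is $O(D^{-2}\log^6n)$.

A live tile lies in $n^{o(1)}$ short conflicts, so each variable occurs in $n^{o(1)}$ tests of kinds (b)--(d). Thus Lemma \ref{LLL} applies. In the outcome it provides, we accept the activated tiles. A surviving tile $c$ stays live unless $C-c$ is activated for some short conflict $C\ni c$. By (a) and (e), the accepted tiles are disjoint and (I2) is preserved. By (d) and (e), so is (I3).

Let $q$ remain uncovered, and let $u$ be its old main degree. The probability that no tile containing $q$ is activated is $(1+\theta u+O(\theta^2))^{-1}$. By (b) and (c), the reserve degree of $q$ is multiplied by $1+\theta u$, and its main degree by $(1-\theta)(1+\theta u)$, in both cases up to an additive error $O(\theta^{5/4})$. In particular, for a required point the new main degree $u'$ satisfies $u'-1=(u-1)(1+\theta u)+O(\theta^{5/4})$. For a spare point $u=0$. As there are $O(1/\theta)$ rounds, (I4) follows.

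\medskip\noindent{\bf Step 3: completion.} After round $R$, every uncovered required point has reserve degree at least $\zeta T/6$. Let each such point pick one of its live reserve tiles, with probability proportional to $x$. A tile $c$ is then picked with probability at most $6x(c)/(\zeta T)$.

Put $\eta=1/2$ for all these choices. Take as tests the indicators that two intersecting tiles are picked, or that all tiles of a conflict are picked. By (I2)--(I4), every load is at most $24(2k\Gamma+3\Gamma+1)/(\zeta T)\le1/4$. By Lemma \ref{LLL}, the picked tiles can be chosen so that they complete the accepted tiles to the desired set.
\end{proof}

\section{Absorption}

Let $G$ satisfy the hypotheses of Theorem \ref{main}, and let each edge $e$ have a list $\LL(e)$ of $\Delta$ colors. By Hakimi's theorem \cite{Hak}, $G$ has an orientation with indegrees at most $\lceil\mad(G)/2\rceil$. After decreasing $\eps$, we may assume that $\eps<1/2$ and that all indegrees are at most $(1-\eps)\Delta/2$.

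Attach infinite trees, oriented away from $G$, so that the graph becomes $\Delta$-regular, and give the new edges arbitrary lists of size $\Delta$. We continue to call the graph $G$, and we call its orientation the {\em full orientation}.

Remove directed cycles from the full orientation, one at a time, until none remains. The oriented edges that are left are called {\em arcs}. Their degrees satisfy $d^+(v)-d^-(v)\ge\eps\Delta$, and hence $d^-(v)\le(1-\eps)d^+(v)$. Every vertex has finitely many ancestors. A {\em random walk} repeatedly follows a uniformly random outgoing arc. Start one walk at every vertex. By induction, the expected number of walks at $v$ after $i$ steps is at most $(1-\eps)^id^+(v)/(\eps\Delta)$. Hence
\begin{equation}\label{walk}
\begin{gathered}
\text{the expected number of walks at $v$ after $i$ steps is at most }(1-\eps)^i/\eps,\\
\text{the expected number whose $i$-th arc is $e$ is at most }1/(\eps\Delta).
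\end{gathered}
\end{equation}

Put $\tau=\eps^2/100$. Choose a large integer $L$, and put $\nu=(1-\eps)^{L/2}$. Then choose constants
$$\nu\gg\kappa\gg\xi\gg\delta\gg\vartheta\gg\sigma\gg\zeta>0,$$
each sufficiently small in terms of all earlier ones. Put $\gamma=\kappa/2$, and let $\Delta$ be large. Constants implicit in $O_\eps$ depend only on $\eps$, and those in $O_L$ only on $\eps$ and $L$. Those in $O$ may depend on all the constants, unless stated otherwise.

\subsection{A fractional coloring}

The {\em frequency} $f_v(c)$ is the proportion of edges at $v$ whose list contains $c$, so that $\sum_cf_v(c)=\Delta$. A color occurring at $v$ is {\em major} at $v$ if $f_v(c)\ge1-\kappa$, and {\em minor} otherwise. Let $A_v$ be the set of major colors. We call $v$ {\em tight} if the frequencies of its minor colors sum to less than $\xi\Delta$, and {\em loose} otherwise.

Let $v$ be tight. Then $(1-\xi)\Delta\le|A_v|\le\Delta/(1-\kappa)$. Put $j_v=\max(0,\Delta-|A_v|)$. A minor color is {\em heavy} at $v$ if $f_v(c)\ge\kappa^2$, and {\em rare} at $v$ if $f_v(c)<\Delta^{-0.1}$. At most $\kappa\Delta$ colors are heavy. At a loose vertex no color is called heavy or rare.

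For each edge $e$ at a vertex $v$, we give the colors of $\LL(e)$ distinct {\em names} at $v$. A color that is not rare is its own name. The rare colors are named by the major colors missing from $\LL(e)$, as long as these last. At most $j_v$ rare colors remain, and they receive artificial names. We use one set of $j_v$ artificial names on half of the edges at $v$, and a disjoint set on the other half.

Let $f'_v(c)$ be the proportion of edges at $v$ on which the name $c$ occurs. Then $f'_v(c)\ge1-\kappa$ for $c\in A_v$, and $f'_v(c)<1-\kappa$ for all other names.

\begin{lemma}\label{frac}
There are numbers $y(e,c)=(1\pm\gamma)/\Delta$, for $c\in\LL(e)$, with $\sum_cy(e,c)=1$ and the following property. Let $\lambda_v(c)$ be the sum of $y$ over the occurrences of the name $c$ at $v$. Then every $c\in A_v$ satisfies
$$\lambda_v(c)\le\begin{cases}1-(1-\gamma)(1-f'_v(c))-\gamma\eps j_v/\Delta&\text{if $v$ is tight},\\ 1-\gamma\eps\xi/2&\text{if $v$ is loose}.\end{cases}$$
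\end{lemma}

\begin{proof}
On edges that are not arcs, put $y=1/\Delta$. We treat each vertex $v$ after its ancestors and choose $y$ on its outgoing arcs. Such an arc starts with $(1-\gamma)/\Delta$ on every color, and distributes a further mass $\gamma$ with at most $2\gamma/\Delta$ on each color. By the max-flow min-cut theorem, it suffices to check the following for each $S\subseteq A_v$. If every outgoing arc puts as little mass as possible on the names in $S$, then the total mass on $S$ is at most the sum of the stated bounds over $S$.

Let $n=\min(|S|,\Delta)$, and let $n_e\le n$ be the number of names of $S$ on $e$. The mass that $e$ puts on $S$ is at most $(n_e+s_e\gamma\min(n_e,\Delta-n_e))/\Delta$. Here $s_e$ is $1$ for an incoming arc, $-1$ for an outgoing arc, and $0$ otherwise. The numerator has slope at least $1-\gamma$ as a function of $n_e$, and $\sum s_e\le-\eps\Delta$. Comparing with $n_e=n$, we see that the total mass is at most
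$$\gamma n+(1-\gamma)\sum_{c\in S}f'_v(c)-\gamma\eps\min(n,\Delta-n).$$

If $v$ is tight, then $\min(n,\Delta-n)\ge|S|j_v/\Delta$, which gives the bound. Suppose that $v$ is loose. Then $\sum_{c\in S}f'_v(c)\le\min(n,(1-\xi)\Delta)$. If $n\le(1-\xi/2)\Delta$, we use $\min(n,\Delta-n)\ge\xi|S|/2$. Otherwise the mass is at most $n-(1-\gamma)\xi\Delta/2$, and we use $|S|\le2\Delta$.
\end{proof}

We also have $\lambda_v(c)\ge1-2\kappa$ for $c\in A_v$, and $\lambda_v(c)\le1-\kappa/2$ for all other names.

\subsection{Gadgets}

Put $m=\lfloor\delta\Delta\rfloor$, $M=10^5m$ and $r=\lfloor\nu m\rfloor$, and take the graph of Fact \ref{template}. Call the elements of $X$ {\em sockets}. Choose greedily $4m$ elements of $Z$, no two of which have a common neighbor, and call them {\em flexible}. Delete other elements of $Z$ until $M+r$ remain. The remaining $3M+r$ elements of $Y\cup Z$ are the {\em positions}. After the removal of any $r$ flexible positions, the sockets can be perfectly matched to the remaining positions. Fix one such matching for each $r$-set. Choosing the $r$-set uniformly at random gives the {\em random matching}.

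Every tight vertex $v$ receives its own copy of this graph, called its {\em template}. Call $c\in A_v$ {\em risky} if, with probability more than $10^{-3}$, a random walk of $L+1$ steps from $v$ moves to a vertex at which $c$ is heavy. At most $10^3(L+1)\kappa\Delta$ colors are risky. Split $A_v$ into $A'_v$ and $A''_v$, where $|A'_v|=\lceil\Delta/2\rceil$ and $A'_v$ contains all risky colors.

Assign $2m$ flexible positions to $A'_v$ and all other positions to $A''_v$. For each of these two sets, declare $m$ of its flexible positions {\em open} and the other $m$ {\em spare}. Fill the positions with distinct colors, using independent uniformly random permutations of $A'_v$ and $A''_v$. The colors so placed are the {\em template colors} of $v$. The {\em list} $(c_1,\dots,c_t)$ of a socket consists of the colors on its neighbors. It has at most $100$ colors, at most one of which is risky.

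Given a socket of $v$ and a possible list $(c_1,\dots,c_t)$ for it, we perform the following experiment. Say that a vertex {\em passes} a set of colors if it is tight and all these colors are major at it.
\begin{enumerate}
\item Choose a random outgoing arc $vw$, called the {\em stem}. It {\em carries} $c_1,\dots,c_t$. If $w$ does not pass these colors, then $w$ is an {\em end} and step 2 is skipped.
\item For $1\le i<t$, start an independent random walk at $w$, called the $i$-th {\em wire}. Its arcs carry $c_i$ and $c_{i+1}$. It stops when it reaches a vertex that does not pass these two colors, or after $L$ steps. Its last vertex is an {\em end}.
\item The experiment {\em succeeds} if the wires are disjoint apart from $w$, every arc has its carried colors in its list, and at most one of the colors carried to any end is heavy there.
\item After a success, the stem and wires form a tree. Every other edge of $G$ between vertices of this tree is a {\em chord}. Each chord in turn receives, and carries, a uniformly random color of its list that is heavy at neither endpoint and differs from all colors used so far.
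\end{enumerate}
The result of a successful experiment, together with the socket and list, is a {\em gadget} with {\em hub} $v$. It has $O_\eps(L)$ vertices.

The experiment succeeds with probability at least $1/2$. Indeed, two wires meet with probability $O(1/\Delta)$, and some arc lacks a carried color with probability $O_L(\kappa)$. A color that is not risky is carried to a vertex at which it is heavy with probability at most $2\cdot10^{-3}$, and there are at most $100$ such colors.

A gadget has $t$ {\em states}. In state $h$, the stem has color $c_h$. The $i$-th wire is colored alternately, starting with $c_i$ if $i<h$ and with $c_{i+1}$ if $i\ge h$. The chords keep their colors. Each state is a proper coloring. At a vertex other than the hub and the ends, each carried color is used exactly once in every state.

Let $\beta(B)$ be the probability that the socket of the gadget $B$ has the list of $B$, multiplied by the probability that the experiment produces $B$, conditional on success. The random matching determines a random state of $B$. Let $g(e,c)$ be the sum, over all gadgets $B$, of $\beta(B)$ times the probability that this random state gives $e$ the color $c$.

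\begin{lemma}\label{gadget}
The total $\beta$-weight of the gadgets
\begin{enumerate}
\item[(a)] that contain two given vertices is $O_L(\delta)$;
\item[(b)] in which a given edge carries a given color is $O_L(\delta/\Delta)$;
\item[(c)] that carry a given major color and some minor color to a given tight end is $O_L(\delta\xi)$;
\item[(d)] that carry a given major color to a given tight end is $O_\eps(\delta\nu^2)+O_L(\delta\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A tree with $h$ vertices is produced with probability $O_L(\Delta^{1-h})$, and $O_L(\Delta^{h-2})$ such trees contain two given vertices. A hub has $O_\eps(\delta\Delta)$ sockets. This gives (a).

A socket has one given color in its list with probability $O_\eps(1/\Delta)$, and two given colors with probability $O_\eps(1/\Delta^2)$. A chord receives a given color with probability at most $2/\Delta$. This gives (b).

By (\ref{walk}), the gadgets in which a given arc carries two given colors have weight $O_L(\delta/\Delta^2)$. At a tight vertex there are at most $\xi\Delta^2$ pairs consisting of an edge and a minor color of its list. This gives (c). An end counted in (d) but not in (c) is reached after exactly $L+1$ steps, so (d) follows from (\ref{walk}).
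\end{proof}

\subsection{Tiles}

At a tight vertex $v$ we group names into {\em units}. Each major color forms a unit. Among the other names, consider those with $f'_v\ge\Delta^{-0.1}$. Each of them with $\lambda_v\ge\vartheta$ forms a unit. The rest of them are packed greedily into units whose total $\lambda_v$ lies in $[\vartheta,2\vartheta)$, leaving out a remainder of total less than $\vartheta$. Every unit has at most $\Delta^{0.1}$ names.

Besides filling the templates, we make the following independent random choices.
\begin{itemize}
\item Each tight vertex {\em selects} exactly $\Delta$ units by Fact \ref{pivotal}, with probabilities $q_U$ to be fixed in Lemma \ref{balance}. A selected unit that is not a template color is {\em ordinary}.
\item For each color $c$ occurring at a vertex $v$, we toss a coin that shows ``spare'' with probability $\delta$ and ``open'' otherwise.
\item Each pair of vertices is {\em reserved} with probability $\sigma$.
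\end{itemize}
A pair $(v,c)$ is called a {\em slot}, and its status is defined as follows. If $v$ is tight and $c$ is major, the slot is open or spare when $c$ is on a position of that kind, and {\em closed} otherwise. If $v$ is tight and $c$ is a minor color lying in a selected unit, the slot is closed. In all other cases, including all rare colors, the status is shown by the coin.

The required points of our tile system are the pairs of vertices, the sockets of tight vertices, the ordinary units and the open slots. The spare points are the spare slots and a second copy $e^*$ of each reserved pair $e$.

A color $c$ on an edge $e$ can be used at an endpoint $v$ in three ways. An {\em open use} covers the slot $(v,c)$ and needs it to be open. A {\em spare use} covers this slot and needs it to be spare. A {\em unit use} covers the unit containing the name of $c$ on $e$, and needs this unit to be ordinary. If $c$ is rare at $v$, a unit use also covers the slot $(v,c)$, which must be open for a main tile and spare for a reserve tile.

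A {\em cell} is a single edge $e$ carrying a single color $c\in\LL(e)$. We now list the {\em candidates} for tiles, each with a {\em target weight}. The first three kinds are main tiles and the others are reserve tiles.
\begin{enumerate}
\item[(T1)] A gadget $B$, with target $\beta(B)$. It needs its socket to have the right list and all its pairs of vertices to be unreserved. It covers the socket and these pairs. The colors of the stem make no use at the hub. The colors that the tree carries to an end make open uses there. Every other color carried at a vertex makes a unit use if the vertex is tight and the color is major, and an open use otherwise.
\item[(T2)] A cell $(e,c)$ that covers $e$ and needs $e$ to be unreserved. It makes an open use or a unit use at each endpoint. The total target $y_0(e,c)=(1-\sigma)y(e,c)-g(e,c)$ is split among the four possibilities as if the two endpoints chose independently. An endpoint $v$ chooses the open use with probability $1$ if $v$ is loose or the name of $c$ lies in no unit, with probability $\varphi_v(c)$ if $v$ is tight and $c$ is major, and with probability $0$ otherwise.
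\item[(T3)] A cell $(e,c)$ that covers $e$, needs $e$ to be reserved, and makes two open uses. Its target is $\sigma y(e,c)$.
\item[(T4)] A gadget $B$ as in (T1), except that all uses are spare, and all its pairs must be reserved and are covered through their second copies. Its target is $\zeta\beta(B)$.
\item[(T5)] A cell $(e,c)$ that covers $e$ and makes two spare uses. Its target is $\zeta/\Delta$.
\item[(T6)] A cell $(e,c)$ that needs $e$ to be reserved, covers $e^*$, and makes one unit use and one spare use. Its target is $\zeta/\Delta$.
\end{enumerate}
By Lemma \ref{gadget}(b), $y_0(e,c)=(1-O_L(\delta))y(e,c)$. A candidate {\em fits} if all its needs are met. The tiles are the candidates of positive target that fit. The weight of a tile is its target divided by the probability that it fits.

\begin{lemma}\label{balance}
For every tight vertex $v$, one can choose numbers $q_U$ with sum $\Delta$ and numbers $\varphi_v(c)\in[0,4\nu\delta]$ such that the total target of the main candidates covering a unit $U$ equals the probability that $U$ is ordinary. Moreover, $q_U\ge1-2\kappa$ if $U$ is a major color, and $\vartheta/2\le q_U\le\lambda_v(U)$ otherwise.
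\end{lemma}

\begin{proof}
We omit the subscript $v$. A unit $U$ that is not a major color is covered only by cells. Let $q_U$ be the sum of $y_0$ over the occurrences of its names. Then $q_U=(1-O_L(\delta))\lambda(U)$, and $U$ has the stated properties.

Let $s$ be the sum of $f'$ over the names outside $A$, so that $s\ge j$. Let $d=\Delta-\lambda(A)-\sum q_U$, where the sum is over the units just treated. Artificial names with $f'<\Delta^{-0.1}$ have total $\lambda$ at most $4j\Delta^{-0.1}$. Hence $0\le d\le K\delta s+\vartheta$ for some $K=O_L(1)$. We claim that
\begin{equation}\label{room}
\sum_{c\in A}\min(1-\lambda(c),\nu\delta/4)\ge d.
\end{equation}
Put $u_c=1-f'(c)+j/\Delta\le2\kappa$. Since $\sum_{c\in A}(1-f'(c))=|A|-\Delta+s\ge s-j$, we have $\sum u_c\ge s/2$. Lemma \ref{frac} gives $1-\lambda(c)\ge\gamma\eps u_c$. So the summand in (\ref{room}) is at least $\nu\delta u_c/(8\kappa)$, and the sum is at least $2K\delta s$. This proves (\ref{room}) unless $d\le2\vartheta$.

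If $d\le2\vartheta$, then $d\le\nu\delta/4$, and it suffices to show that $\sum_{c\in A}(1-\lambda(c))\ge d$. For $j=0$ this sum is at least $\Delta-\lambda(A)\ge d$. For $j\ge1$ it is at least $\gamma\eps/2\ge2\vartheta$. This proves the claim. Hence we may choose $q_c\in[\lambda(c),\min(1,\lambda(c)+\nu\delta/4)]$ for $c\in A$ so that all the $q_U$ sum to $\Delta$.

Fix $c\in A$, and let $A^*$ be the one of $A',A''$ that contains it. Let $\pi=O_\eps(\delta)$ be the probability that $c$ is a template color. Then $c$ is ordinary with probability $q_c(1-\pi)$. The random matching uses every position except for $r$ random flexible ones. So the stems of gadgets with hub $v$ contribute $\pi-r/(2|A^*|)$ to $\sum_eg(e,c)$.

Let $o$ be the part of $\lambda(c)$ taken by the cells (T3) and, through $g$, by the open uses of gadgets at $v$. The latter come from ends and from rare colors named $c$. By Lemma \ref{gadget},
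$$o\le2\sigma+O_\eps(\delta\nu^2)+O_L(\delta\kappa)\le\nu\delta/4.$$
A gadget that covers the unit $c$ uses the color $c$ at $v$ exactly once in every state. So if $\varphi(c)=0$, the total target covering this unit is $\lambda(c)-\pi+r/(2|A^*|)-o$. This exceeds $q_c(1-\pi)$ by
$$\frac r{2|A^*|}-(q_c-\lambda(c))-\pi(1-q_c)-o.$$
Here $r/(2|A^*|)=(1\pm4\kappa)\nu\delta$ and $\pi(1-q_c)=O_\eps(\delta\kappa)$, so the excess lies in $[0,2\nu\delta]$. As $\sum_ey_0(e,c)\ge1/2$, a suitable $\varphi(c)\le4\nu\delta$ removes it.
\end{proof}

Call a vertex of a gadget {\em critical} if some color carried at it is heavy there. Such a vertex is an end, and it has only one such color. At a tight vertex, a gadget needs $O_\eps(L)$ major colors to be selected, and $O_\eps(L)$ other units not to be selected. Each of the latter has $q_U\le2\kappa^2$, except possibly one unit at a critical vertex, which has $q_U\le1-\kappa/2$. By the union bound and negative correlation,
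\begin{equation}\label{fit}
\begin{gathered}
\text{these needs are met with probability at least $\kappa/4$ at a critical vertex,}\\
\text{and with probability at least $1/2$ at any other vertex.}
\end{gathered}
\end{equation}
The templates, coins and reservations are independent of the selections. It follows that every candidate fits with probability $\Omega(1)$, where for a gadget we condition on its socket having the right list.

A color lies in at most $100$ lists of a template. So the counting in Lemma \ref{gadget} gives the following in every outcome, for $1\le i\le3$.
\begin{equation}\label{count}
\begin{gathered}
\text{The tiles containing $i$ given vertices have total weight }O(\Delta^{2-i}).\\
\text{Those among them that carry a given color, or cover a given socket}\\
\text{of one of these vertices, have total weight }O(\Delta^{1-i}).
\end{gathered}
\end{equation}

To control two-colored paths we need some further notation. Let $a\ne b$ be colors. For $c\in\{a,b\}$, put $\theta_u(c)=\one[U\text{ is selected}]/q_U$ if $u$ is tight and $c$ is a minor color lying in the unit $U$. Otherwise put $\theta_u(c)=1$. Call $u$ {\em blocked} if $a$ and $b$ lie in the same selected unit at $u$. Put $\omega_u=0$ if $u$ is blocked, and
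$$\omega_u=(\theta_u(a)+\tau)(\theta_u(b)+\tau)$$
otherwise. By negative correlation, $\E\omega_u\le(1+\tau)^2$.

The {\em slots of a tile} are the pairs $(u,c)$ such that one of its edges at $u$ carries $c$. For a slot $p$ of a gadget $B$, put $\mu_B(p)=1$ if $p$ is carried by the stem at the hub, $\mu_B(p)=\kappa^2$ if the vertex of $p$ is critical, and $\mu_B(p)=\sqrt\nu$ otherwise.

\begin{lemma}\label{outcome}
There is an outcome of the random choices with the following properties.
\begin{enumerate}
\item[(a)] Every edge, socket and ordinary unit has main degree $1\pm\Delta^{-1/30}$ and reserve degree at least $\zeta\vartheta/4$. Every other required point has main degree at most $1$.
\item[(b)] Every vertex meets at most $2\sigma\Delta$ reserved edges. For any two colors, it has at most $\sqrt\Delta$ neighbors that hold both colors in the list of one socket.
\item[(c)] For all $a\ne b$, if $N$ is the in-neighborhood or out-neighborhood of a vertex in the full orientation, then $\sum_{u\in N}\omega_u\le(1+\tau)^2|N|+\Delta^{2/3}$.
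\item[(d)] For all $a\ne b$ and every slot $p$ with color $a$ or $b$,
$$\sum_Bw(B)\sum_{p'=(u',c')}\frac{\mu_B(p')}{\mu_B(p)}\,\omega_{u'}\le\tau^3.$$
Here $B$ runs over the tiles (T1) having $p$ as a slot, and $p'$ over the slots of $B$ at other vertices with $c'\in\{a,b\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first compute expectations. For an edge we condition on whether it is reserved, for a socket on its list, for a unit on its being ordinary, and for a slot on its status. In each case the expected degree is the total target of the relevant candidates, divided by the probability of the condition.

The expected main degree is therefore exactly $1$ for edges and sockets, and also for units by Lemma \ref{balance}. Their expected reserve degree is at least $\zeta\vartheta/2$. For the other required points, Lemmas \ref{frac}--\ref{balance} give the following bounds on the expected main degree:
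\begin{itemize}
\item $O_L(\delta)$ for a nonadjacent pair;
\item $(\lambda_v(c)+O_L(\delta))/(1-\delta)\le1-\gamma\eps\xi/4$ for an open slot at a loose vertex;
\item $O_\eps(\nu)$ for an open major slot at a tight vertex, since such a slot is open with probability at least $\delta$;
\item $O_L(\delta/\kappa)$ for an open minor slot at a tight vertex.
\end{itemize}
In fact, the tiles having a given rare slot have total weight $O(\Delta^{-0.1})$ in every outcome, by (\ref{count}).

Consider (d). By (\ref{fit}), conditional on $B$ fitting, $\omega_{u'}$ has mean at most $5/\kappa$ if $u'$ is critical, and at most $3$ otherwise. Split the sum according to $\mu_B(p)$.
\begin{itemize}
\item The terms with $\mu_B(p)=1$ belong to at most $100$ sockets. Even conditional on all choices at the hub, each socket has expected main degree at most $3$. So these terms contribute $O_\eps(L\sqrt\nu)$.
\item The gadgets with $\mu_B(p)=\sqrt\nu$ have expected weight $O_\eps(\nu)$, by Lemma \ref{gadget}. They also contribute $O_\eps(L\sqrt\nu)$.
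\item The gadgets with $\mu_B(p)=\kappa^2$ have expected weight $O_L(\xi)$, by Lemma \ref{gadget}(b),(c). They contribute $O_L(\xi/\kappa^3)$.
\end{itemize}
The total is less than $\tau^3/2$.

We turn to concentration. Take one of the sums in (a) or (d), and call the one or two vertices of its point or slot its {\em own} vertices. For a major color at a tight vertex, we condition also on its place in the permutation; by symmetry, this does not affect the bounds above.

First fix all choices at the own vertices. Regard all choices at any other vertex as one variable, and each reservation as one variable. By (\ref{count}), and since a unit has at most $\Delta^{0.1}$ names, each of these variables affects the sum by $O(\Delta^{-0.9})$, and the effects add up to $O(1)$. By Fact \ref{azuma}, the sum is concentrated around its conditional mean. This finishes the terms of (d) with $\mu_B(p)=1$.

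In the other cases, consider this conditional mean as a function of the choices at the own vertices. A transposition, or a change in the selection of one unit, affects it by $O(\Delta^{-0.9})$. A coin affects it by $O(\Delta^{-0.1})$, and the effects of the coins add up to $O(1)$. For a pair or a socket, these bounds follow from (\ref{count}). For a unit or a slot that is not rare, a tile depends on the status of a second color at the own vertex only if it is a gadget or a cell with a rare color. The relevant gadgets that carry a given second color have expected weight $O(1/\Delta)$, and the cells with a given rare color have weight $O(\Delta^{-0.1})$. Thus Facts \ref{azuma} and \ref{pivotal} show that each sum deviates from its mean by more than $\Delta^{-1/30}$ with probability $\exp(-\Delta^{\Omega(1)})$.

By Chernoff's bound, each statement in (b) and (c) also fails with probability $\exp(-\Delta^{\Omega(1)})$. Every bad event depends only on choices within bounded distance of some vertex. Only the colors occurring within that distance matter, so each variable is involved in $\Delta^{O(1)}$ events, and each event involves $\Delta^{O(1)}$ variables. Lemma \ref{LLL}, with all $\eta_v$ equal to a suitable negative power of $\Delta$, completes the proof.
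\end{proof}

Fix this outcome. Each point lies in $\Delta^{O(1)}$ tiles. So for a large constant $\Gamma$, deleting the tiles of weight less than $\Delta^{-\Gamma}$ changes every degree by at most $1/\Delta$; we delete them. To each open slot and each nonadjacent pair we add {\em dummy} tiles of weight $1/\Delta$ containing only that point. We add enough of them to make its main degree $1\pm1/\Delta$ and its reserve degree $1$.

All codegrees are $O(\Delta^{-0.1})$. This follows from (\ref{count}) and the bound on the size of a unit, except for two points that are slots or units at one vertex. If a cell covers both of them, then one is a rare slot, whose degree without dummy tiles is $O(\Delta^{-0.1})$. The gadgets covering both, with one of the two colors on a chord, have weight $O(1/\Delta)$. In the remaining gadgets both colors lie in the list of the socket. When we count their trees and choose the hub last, Lemma \ref{outcome}(b) shows that they have weight $O(\Delta^{-1/2})$.

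Thus (A1) and (A2) hold with $n=\Delta$, $\alpha=1/40$ and suitable constants.

\subsection{Bichromatic chains}

Fix colors $a\ne b$, and consider the slots with these colors at unblocked vertices. Let $J$ exchange $(u,a)$ and $(u,b)$. An {\em $(a,b)$-chain} of length $\ell$ is a sequence of tiles $B_1,\dots,B_\ell$, together with slots $p_i,p'_i$ of $B_i$ at different vertices, such that $p_{i+1}=Jp'_i$ for $i<\ell$. Its weight is $\prod w(B_i)$. It is {\em closed} if $p_1=Jp'_\ell$.

Let $Q(p,p')$ be the total weight of the tiles having both $p$ and $p'$ as slots if these slots lie at different vertices, and $0$ otherwise. Let $S$ be the diagonal matrix with
$$S(u,a)=\frac1{S(u,b)}=\sqrt{\frac{\theta_u(b)+\tau}{\theta_u(a)+\tau}},$$
and put $P=SQS$. The matrix $P$ is symmetric, $S$ and $S^{-1}$ are bounded, and $PJ=S(QJ)S^{-1}$. So the entries of $(PJ)^\ell$ are, up to bounded factors, the weights of the chains of length $\ell$ with prescribed ends. Put $\rho=1-\eps^2/3$.

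\begin{lemma}\label{norm}
The operator norm of $P$ on $\ell^2$ is at most $\rho$.
\end{lemma}

\begin{proof}
We split the tiles into three classes.

The first class consists of the cells (T2) whose color is rare at neither endpoint. Those with edge $uv$ and color $c$ have total weight at most $(1+\tau)\theta_u(c)\theta_v(c)/\Delta$. So they contribute at most $(1+\tau)\sqrt{\omega_u\omega_v}/\Delta$ to the corresponding entry of $P$. Put $t=\sqrt{(1-\eps)/(1+\eps)}$. For an edge directed from $u$ to $v$ in the full orientation, use
$$2\sqrt{\omega_u\omega_v}\,x_ux_v\le t\omega_vx_u^2+t^{-1}\omega_ux_v^2.$$
A vertex of indegree $i\le(1-\eps)\Delta/2$ satisfies $t(\Delta-i)+i/t\le\Delta\sqrt{1-\eps^2}$. By Lemma \ref{outcome}(c), this part of $P$ has norm at most $(1+5\tau)\sqrt{1-\eps^2}$.

The second class consists of the gadgets (T1). Such a gadget $B$ contributes at most $\tau^{-2}w(B)\sqrt{\omega_u\omega_{u'}}$ to the entry of two of its slots $p,p'$ at vertices $u,u'$. We use
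$$2\sqrt{\omega_u\omega_{u'}}\,x_px_{p'}\le\frac{\mu_B(p')}{\mu_B(p)}\omega_{u'}x_p^2+\frac{\mu_B(p)}{\mu_B(p')}\omega_ux_{p'}^2.$$
By Lemma \ref{outcome}(d), this part has norm at most $\tau$.

The third class consists of all other tiles. The cells (T3) give row sums $O(\sigma)$ by Lemma \ref{outcome}(b), with a constant independent of $\sigma$ and $\zeta$. The reserve tiles give row sums $O(\zeta)$, with a constant independent of $\zeta$. The remaining cells (T2) give row sums $O(\Delta^{-0.1})$ at rare slots and $O(1)$ elsewhere, and each of them has a rare slot. So their part has norm $O(\Delta^{-0.05})$. Altogether the third class has norm at most $\tau$.

Finally, $(1+5\tau)\sqrt{1-\eps^2}+2\tau\le\rho$.
\end{proof}

\begin{lemma}\label{chains}
Let $\ell\ge1$.
\begin{enumerate}
\item[(a)] The $(a,b)$-chains of length $\ell$ with given first and last slots have total weight $O(\rho^\ell/\Delta)$.
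\item[(b)] Fix $a$ and two vertices $u,u'$. The $(a,b)$-chains of length $\ell$ that start with $(u,b)$ and finish at $u'$ have total weight $O(\rho^\ell)$, summed over all $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{count}), the entries of $P$ are $O(1/\Delta)$ and its row sums are $O(1)$. Hence its rows have $\ell^2$-norm $O(\Delta^{-1/2})$, and (a) follows from Lemma \ref{norm}.

For $\ell=1$, part (b) is (\ref{count}). For $\ell\ge2$, choose the first tile and its two slots. These choices have total weight $O(\Delta)$, and they determine $b$. Now apply (a) to the rest of the chain.
\end{proof}

Very long cycles will be excluded through short pieces of them. Put $\rho_1=1-\eps^2/4>\rho+\tau$. Take a positive vector $F_0\in\ell^2$, and put $F=\sum_{i\ge0}\rho_1^{-i}(PJ+\tau J)^iF_0$. Then $F$ is positive and
\begin{equation}\label{super}
PJF\le\rho_1F,\qquad \tau JF\le F.
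\end{equation}
Call $\log F(p)$ the {\em height} of the slot $p$; it depends on the pair $\{a,b\}$. Nonzero entries of $P$ are at least $\Delta^{-O(1)}$. So by (\ref{super}), the heights of consecutive slots of a chain differ by $O(\log\Delta)$.

Put $\ell_1=\lceil\log^5\Delta\rceil$. A chain of length $\ell$ is {\em flat} if $\log^2\Delta\le\ell\le2\ell_1$ and none of its slots is more than $\tau\ell$ higher than the lower of its first and last slots.

\begin{lemma}\label{flat}
Every closed chain of length more than $2\ell_1$ contains a flat chain.
\end{lemma}

\begin{proof}
Normalize the heights so that the lowest slot of the chain has height $0$. From its vertex, follow the chain tile by tile in both directions. In each direction, stop on reaching height at least $\log^4\Delta$, or after $\ell_1$ tiles.

If both directions reach this height, their union has length $\Omega(\log^3\Delta)$, and none of its slots is more than $O(\log\Delta)$ higher than either extreme slot. So it is flat. Otherwise one direction gives a chain of length $\ell_1$ with all heights in $[0,2\log^4\Delta]$, and this chain is flat.
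\end{proof}

We declare a set of pairwise disjoint tiles to be a conflict if, for some pair of colors, it can be arranged as a flat chain or as a closed chain of length between $3$ and $2\ell_1$.

\begin{lemma}\label{conflicts}
Conditions (A3) and (A4) hold with $z=e^\tau$ and a suitable constant $\Gamma$.
\end{lemma}

\begin{proof}
Fix a tile $B$. There are $O(1)$ choices for its two slots in a chain. By Lemma \ref{chains}(b), the closed chains through $B$ contribute $O(\sum_\ell z^\ell\rho^\ell)=O(1)$ to (A3).

Now consider a flat chain of length $\ell$ with $B$ in a given place. There are $O(\Delta^2)$ choices for the pair of colors, since both occur at a vertex of $B$. Suppose that $i$ tiles follow $B$. The last slot is at most $\tau\ell$ lower than the slots of $B$, so by (\ref{super}) the choices of these tiles have total weight $O(\rho_1^ie^{\tau\ell})$. The same holds for the tiles preceding $B$. So flat chains contribute
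$$O(\Delta^2)\sum_{\ell\ge\log^2\Delta}\ell\,(\rho_1e^{3\tau})^\ell=o(1).$$
This proves (A3).

Only closed chains matter for (A4). Let $S$ be a set of tiles with $2\le|S|\le\sqrt{\log\Delta}$. There are $\Delta^{o(1)}$ ways to choose the cyclic order of $S$, the slots of its tiles, and which of the gaps between them are nonempty. At least one gap is nonempty.

If some gap is empty, the pair of colors is determined, and each nonempty gap has weight $O(1/\Delta)$ by Lemma \ref{chains}(a). Otherwise there are at least two nonempty gaps. One of them has weight $O(1)$ when summed over the second color, by Lemma \ref{chains}(b), and each of the others has weight $O(1/\Delta)$. In both cases the total is $\Delta^{-1+o(1)}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Lemma \ref{match}, there is a set of pairwise disjoint tiles that covers all required points and contains no conflict. Drop its dummy tiles. For each reserved edge $e$ such that $e^*$ is covered, drop also the cell that covers $e$. This cell is of kind (T3) or (T5), so it covers no unit.

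Among the remaining tiles, every edge of $G$ belongs to exactly one tile, and any two tiles share at most one vertex. Every socket and every ordinary unit is still covered.

Give cells and chords their colors. We choose the states of the gadgets by treating each tight vertex $v$ after its ancestors. An edge at $v$, other than the $3M$ stems with hub $v$, is a cell, a chord, or an arc of a gadget whose hub is an ancestor of $v$. So all these edges are already colored.

The vertex $v$ has at least $\Delta-3M-r$ ordinary units. They account for as many distinct edges at $v$, none of which is a stem with hub $v$ or has a template color of $v$. Hence at most $r$ edges at $v$ other than these stems have a template color. Such a color comes from an open or spare slot, so its position is flexible. We can therefore match the sockets of $v$ to distinct template colors that are not yet used at $v$. This matching determines the states of the gadgets with hub $v$.

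Every edge now has a color from its list. Suppose that two different tiles use a color $c$ at $v$, neither of them on a stem with hub $v$. Then they both cover the slot $(v,c)$, or both cover the unit containing $c$, which is impossible. So the coloring is proper.

Suppose that some cycle is colored with two colors $a$ and $b$. It does not lie in a single tile, since a cycle in a gadget contains a chord, and the color of a chord occurs only once in its gadget. Split the cycle into maximal paths that each lie in one tile. A vertex at which two of these paths meet is not blocked, since otherwise both tiles would cover the same unit. Thus we obtain a closed $(a,b)$-chain in which the tiles meet at distinct vertices.

If some tile occurs twice in this chain, choose two occurrences of one tile that are as close as possible. That tile and the tiles between the two occurrences form a closed chain of distinct tiles. So in either case there is a closed chain of at least two distinct tiles, meeting at distinct vertices. Its length is not $2$, because two tiles share at most one vertex. By Lemma \ref{flat}, it is a conflict or contains one. This contradiction shows that the coloring is acyclic, and its restriction to the original finite graph proves the theorem. \qed

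\section{Open Problems}

The number of colors in Theorem \ref{main} cannot be reduced when $\Delta(G)=\Delta$. Also, the bound $(1-\eps)\Delta$ cannot be replaced by $\Delta-1$. To see this, let $\Delta\ge4$ be even. In an acyclic edge coloring of $K_\Delta$, at most one color class is a perfect matching. So $\Delta$ colors cover at most $\Delta/2+(\Delta-1)(\Delta/2-1)<\binom\Delta2$ edges. Adding a pendant edge gives a graph with maximum degree $\Delta$, maximum average degree $\Delta-1$, and $\chi'_a>\Delta$.

We have not proved Conjecture \ref{conj}. By Theorem \ref{main}, a counterexample of large maximum degree, even to its list version, must contain a subgraph of average degree $(1-o(1))\Delta$. Our argument needs a fixed $\eps$, both for the dispersal in (\ref{walk}) and for the norm bound in Lemma \ref{norm}. This leaves the following questions.

\begin{problem}
Is there a constant $C$ such that $\ch'_a(G)=\Delta(G)$ whenever $\mad(G)\le\Delta(G)-C$?
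\end{problem}

\begin{problem}
Does Theorem \ref{main} remain true when $\mad(G)$ is replaced by the degeneracy of $G$?
\end{problem}

\end{document}
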